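# Sharp Cell-Probe Bounds for Prefix Sums

Claude

*Autonomous unpublished manuscript*

**Abstract**

We determine, up to a constant factor, the redundancy needed to store $n$ bits so that every prefix sum can be retrieved with a fixed number $q$ of adaptive probes. For cells of $w$ bits, $2\lg n\le w\le n^{1/(100q)}$, the optimal memory is

$$n+\Theta\left(\frac{n\lg n\,(\lg w)^{q-1}}{w^q}\right).$$

For arbitrary $q$ we prove a lower bound of $n-1+n/w^{(1+o(1))q}$. The best previous lower bound was $n+n/w^{O(q)}$, by Pătraşcu and Viola (SODA 2010).

We also show that matching brackets and range minima require redundancy $n/w^{O(q)}$, closing gaps left by Viola (2009) and by Liu (2021). The proofs color the cells at random and bound the information that the two color classes can share.

# 1 Introduction

A succinct data structure for prefix sums (or rank) stores $x\in\{0,1\}^n$ in $n+r$ bits and answers each query $\mathrm{Sum}(i):=\sum_{k\le i}x_k$ by probing $q$ cells of $w\ge\lg n$ bits. The excess $r$ is the *redundancy*. Viola [Vio09] proved $r\ge n/\lg^{Aq}n-1$ for non-adaptive probes and $w=\lg n$, where $A$ is an unspecified constant. Pătraşcu and Viola [PV10] extended this to adaptive probes, obtaining

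$$r\ge n/w^{O(q)}; \tag{1}$$

another proof appears in [Vio23]. Data structures of Pătraşcu [Păt08] and Yu [Yu19] achieve $r=\lceil n/w^{\Omega(q)}\rceil$. These results determine $n/r$ only up to a constant power.

For every fixed $q$, we determine $r$ up to a constant factor. All our lower bounds allow adaptive probes.

**Theorem 1.1** (Lower bound for prefix sums). *For every $q\ge1$ there is $\alpha>0$ such that, for all large $n$ and $\lg n\le w\le n^{1/(100q)}$, answering Sum queries with $q$ probes requires redundancy*

$$r\ge\alpha\cdot\frac{n\lg n\,(\lg w)^{q-1}}{w^q}.$$

In the setting of [Vio09], this reads $r=\Omega\big(n(\lg\lg n/\lg n)^{q-1}\big)$. When $q$ grows with $n$, we replace the constant in the exponent of (1) by $1+o(1)$.

**Theorem 1.2** (Any number of probes). *There is an absolute constant $A$ such that, for all large $n$, all $w\ge\lg n$ and all $q\ge 1$, answering Sum queries with $q$ probes requires redundancy*

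$$r\ge n/(w\lg^Aw)^q-1.$$

The matching upper bound is non-adaptive. It implements the spill-over method of [Păt08] with exactly one probe per level.

**Theorem 1.3** (Upper bound). *Let $\rho:=4q^2\lg w$ and suppose $\rho\le w/8$. If $w\ge2\lg n$, Sum queries can be answered with $q$ non-adaptive probes and redundancy*

$$O\big(n(\lg n+\rho)\rho^{q-1}/w^q+(2w)^q\big).$$

*If $\lg n\le w<2\lg n$, the same redundancy is achievable with $q+1$ probes.*

Thus Theorem 1.1 is tight whenever $w\ge2\lg n$. For $w=\Theta(\lg n)$ and $\omega(1)\le q\le w^{o(1)}$, the optimal redundancy is $n/w^{(1\pm o(1))q}$.

The method also handles two related problems. In the first we store a balanced string of $n$ brackets, and $\mathrm{Match}(i)$ returns the partner of bracket $i$. In the second we store an array of $n$ distinct numbers, and $\mathrm{RMQ}(i,j)$ returns the position of the minimum in $[i,j]$.

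**Theorem 1.4** (Lower bound for balanced brackets and range minima). *There is an absolute constant $A$ such that, for all large $n$, all $w\ge\lg n$ and all $q\ge1$, answering Match queries or RMQ queries with $q$ probes requires redundancy*

$$r\ge n/(w\lg^Aw)^{2q}-O(\sqrt n\lg n).$$

*In particular, $r\ge n/w^{12q}-1$.*

For brackets, [Vio09] proved $n/\lg^{2^{O(q)}}n$ for non-adaptive probes and asked for the right exponent. For range minima, Liu and Yu [LY20] proved $n/w^{O(q^2\lg^2q)}$, and Liu [Liu21] improved this to $n/w^{O(q\lg^2q)}$. For $w=\Theta(\lg n)$ and $q\le\lg^{0.99}n$, Theorem 1.4 matches the upper bounds of [Păt08, NS14] up to the constant in the exponent.

## 1.1 Techniques

Suppose that a set $B$ of cells has been *published*, so that it can be read for free. Color every cell red or blue at random. One observer sees $B$ and the red cells, and another sees $B$ and the blue cells. Because the memory is nearly optimal, their views share at most about $p:=r+4w|B|$ bits of information. The coloring is independent of the input, so this holds however the probes are chosen.

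**Gaining one probe per round.** Split the queries into $k\gg p$ intervals, called boxes. If both observers can answer some query in a box, then both know the approximate prefix sum there. This is shared information, so few boxes can be of this kind.

In any other box, a random set of cells is not likely to contain all the unpublished probes of a query. By the Park–Pham theorem [PP24], every query in such a box probes all the cells of some *kernel*, and the box has only $O(\lg 2q)^h$ kernels of size $h$. We publish the kernels of size $h$ after a delay of $h$ rounds. Each round then multiplies $p$ by $w\lg^{O(1)}w$ and accounts for almost one full probe. This gives Theorem 1.2.

**Gaining the logarithms.** When $q$ is fixed and $r$ is too small, the previous argument leaves no probe to spare. We deduce that a typical box has a single *label* cell, whose color decides which observer can answer queries in it.

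Now consider a place where the label changes. If the two labels get different colors, this is where one observer stops being able to answer and the other starts. Both can locate the place without communicating, and both know the prefix sum there unusually precisely. They therefore share $\Omega(\lg w)$ bits for it. So there are only $O(p/\lg w)$ labels, and publishing them multiplies $p$ by just $O(w/\lg w)$. A separate counting argument gains a factor $\lg n$ in the first round. This gives Theorem 1.1.

**Comparison with earlier work.** The principle that correlated answers cannot come from disjoint cells, and the greedy covers that we use, are from [Vio09]. Publishing cells in rounds is from [PV10], where a round saves an unspecified constant fraction of a probe. For Theorem 1.4 we follow [LY20] in choosing input-dependent hard queries and in measuring which intervals contain them. Sunflowers were used for data structure lower bounds in [GM07, NR18], and our use of [PP24] is in the spirit of robust sunflowers [Ros14, ALWZ21]. The ingredients we add are the random coloring of the two views, the delayed publication of kernels, and the argument about changes of label.

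**Organization:** §2 derives the lower bounds for prefix sums from five lemmas, whose proofs are in §3. The upper bound is in §4, brackets and range minima are in §5, and §6 lists open problems.

# 2 Lower bound for prefix sums

**Definition 2.1** (Data structure for prefix sums). *A data structure with $q$ probes consists of a map $Enc:\{0,1\}^n\to(\{0,1\}^w)^u$ and, for each $i\in[n]$, a decision tree of depth at most $q$ that reads cells and outputs $\mathrm{Sum}(i)$ on $Enc(x)$. Its redundancy is $r:=uw-n$.*

We assume that no tree reads a cell twice. In the lower bounds we may assume $r\le n$. Then $uw\le3n$ for all three problems, so $u\le2^{w-1}$. We write $N$ for the largest power of two smaller than $n$.

The following generality will be needed in §5.

**Definition 2.2** (Scheme). *A scheme has a random input $X$, a memory $M$ of $u$ cells, and advice $T$. Both $M$ and $T$ are functions of $X$, and together they determine $X$. Each query $i$ is answered by reading $T$ and adaptively probing a set $Q(i)$ of at most $q$ cells. A set $F=F(X)$ of queries is called hard.*

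The *average* of $f$ over hard queries means $\mathbb E[\sum_{i\in F}f(i)]/\mathbb E|F|$, and *fractions* of hard queries are defined in the same way. For prefix sums, $X=x$ is uniform, $T$ is empty, and $F=[N]$.

A *published set* is any set $B=B(X)$ of cells. Its *cost* is

$$p(B):=uw-H(X)+2H(T)+2+4w\,\mathbb E|B|.$$

Note that $p(B)\ge2$, and that $p(\emptyset)=r+2$ for prefix sums. Let $Z$ list the addresses and contents of the cells in $B$.

Color the cells red or blue uniformly at random, independently of $X$. The *red view* $V$ consists of $T$, $Z$ and the contents of the red cells. The *blue view* $V'$ is defined likewise. By simulating the queries, the red view determines which $i$ have $Q(i)\setminus B$ entirely red, and it determines their answers.

A *box* is a set of queries. It is *red* if it contains a hard query with $Q(i)\setminus B$ entirely red, *blue* under the analogous condition, and *bicolored* if it is both. It may be neither.

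**Definition 2.3** (Correlated scheme). *A scheme is correlated up to $k^*$ if, for every $k\in[p(\emptyset),k^*]$, there is a fixed partition of the queries into boxes such that:*

1. *the expected number of boxes meeting $F$ is at most $ck$;*
2. *for every published set $B$, the fraction of hard queries in bicolored boxes, averaged over the coloring, is at most $c\,(p(B)/k)^{1/20}$.*

*Here $c\ge1$ is a sufficiently large absolute constant.*

We now state the lemmas. The first bounds what the views share.

**Lemma 2.4** (Views). *We have $H(Z)\le2w\,\mathbb E|B|+1$, and $I(V;V')\le p(B)$ for every fixed coloring.*

The next shows that it is expensive for both views to point at the same place of the input.

**Lemma 2.5** (Pointing). *Split $[N]$ into segments of length $g$, grouped into $k$ blocks of $C\ge2$ consecutive segments. Let $V,V'$ be functions of a uniform $x$ with $I(V;V')\le p$. Suppose each of $V,V'$ names at most one segment per block, together with a pair $(i,\mathrm{Sum}(i))$ for some $i$ in that segment or the next. Call a block a hit if both name the same segment in it. The expected number of hits is*

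$$O\big(kC^{-1/16}+p/\lg C+1\big).$$

**Lemma 2.6** (Bicolored boxes). *For prefix sums, split $[N]$ into intervals of length $d$, a power of two. For every published set $B$, the expected fraction of bicolored intervals is $O((p(B)d/N)^{1/20})$. Hence the scheme is correlated up to $N$.*

The following lemma turns correlation into probes.

**Lemma 2.7** (Many probes). *There is an absolute constant $c'$ as follows. Consider a scheme correlated up to $k^*$. Let $0<\epsilon\le1/2$ and $\Lambda:=w\lg(2q)/\epsilon^{c'}$. If a published set $B$ and an integer $J\ge1$ satisfy $p(B)\Lambda^{J-1}\le\epsilon^{c'}k^*$, then the average of $\max(0,J-|Q(i)\setminus B|)$ over hard queries is at most $\epsilon J$.*

The last lemma supplies the factor $\lg n$.

**Lemma 2.8** (First probe). *For prefix sums, suppose an integer $s\in[n^{0.98},n]$ satisfies $r\le(s\lg n)/10$. Then some published set of at most $qs$ cells is probed by all but an $O(n^{-1/4})$ fraction of the hard queries.*

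## 2.1 Proof of Theorem 1.2

The theorem is trivial for $q>w$, so assume $q\le w$. We show that every scheme correlated up to $k^*$ satisfies

$$p(\emptyset)\ge k^*/(w\lg^{O(1)}w)^q. \tag{2}$$

Take $B=\emptyset$, $\epsilon:=1/\lg w$ and $J:=\lfloor q/(1-\epsilon)\rfloor+1$. Then $J-q>\epsilon J$, so the conclusion of Lemma 2.7 is false. Its hypothesis must fail, that is, $p(\emptyset)>\epsilon^{c'}k^*/\Lambda^{J-1}$. Now $J-1\le q(1+2\epsilon)$, $\Lambda=w\lg^{O(1)}w$ and $\Lambda^{2\epsilon}=O(1)$. This proves (2).

By Lemma 2.6, we can apply (2) with $k^*=N\ge n/2$ and $p(\emptyset)=r+2\le2(r+1)$. ∎

## 2.2 Proof of Theorem 1.1

Hidden constants in this proof depend only on $q$. We take $\alpha$ small, and then $n$ large in terms of $q$ and $\alpha$. For $1\le j\le q$ put

$$b_j:=\alpha n(\lg w)^{q-j}/w^{q-j+1},$$

and suppose for contradiction that $r\le b_1\lg n$. We prove the following by induction on $j$.

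> $(\star_j)$ There is a published set $B_j$ with $\mathbb E|B_j|=O(b_j)$ such that all but a $w^{-\Omega(1)}$ fraction of the hard queries probe at least $j$ cells of $B_j$.

Lemma 2.8 with $s=\lceil10b_1\rceil$ gives $(\star_1)$. Now assume $(\star_j)$ with $j<q$, and write $B:=B_j$. Since $r\le wb_1\le wb_j$, we can fix $p=\Theta(wb_j)$ with $p\ge p(B)$. Note that $N/p=w^{q-j-o(1)}$.

Split $[N]$ into boxes of length $d$, a power of two with $d=\Theta(N/(p\sqrt w))$. By Lemma 2.6,

$$\text{a random box is bicolored with probability }O(w^{-1/40}). \tag{3}$$

*Labels:* Let $s:=\lceil\lg^2w\rceil$, and make the following definitions for each input $x$.

- A box is *loose* if it has $s$ queries whose sets $Q(i)\setminus B$ are pairwise disjoint.
- A cell $z$ is a *center* of a box if the box has $s$ queries whose sets $Q(i)\setminus B$ contain $z$ and are otherwise pairwise disjoint.

In both cases queries may be repeated. So $Q(i)\setminus B=\emptyset$ makes a box loose, and $Q(i)\setminus B=\{z\}$ makes $z$ a center. A box that is not loose and has exactly one center is *labeled*, and that center is its *label*.

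Since $(1-2^{-q})^s\le1/w$, a box takes the color of a given center except with probability $1/w$. In the same way, a loose box is bicolored except with probability $2/w$. A box with two centers is bicolored with probability at least $1/2-2/w$. By (3), only an $O(w^{-1/40})$ expected fraction of the boxes are loose or have two centers.

We next show that most queries probe a center. In a box that is not loose, take a maximal pairwise disjoint family of sets $Q(i)\setminus B$. Its union $U$ has fewer than $sq$ cells and meets every such set of the box. For each $z\in U$ that is not a center, apply the same argument to the sets containing $z$, with $z$ removed. This gives fewer than $sq$ further cells, which meet each of those sets outside $z$.

Let $B'$ be $B$ together with all these cells, at most $2s^2q^2$ per box. If a query lies in a box that is not loose and probes no center of it, then it probes two cells of $B'\setminus B$. By $(\star_j)$, it suffices to show that only a $w^{-\Omega(1)}$ fraction of queries probe $j+2$ or more cells of $B'$.

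This is trivial if $j=q-1$. Otherwise let $J:=q-j-1\ge1$. We have

$$p(B')\le p+8ws^2q^2N/d\le p\,w^{3/2+o(1)}\le N\,w^{-J+1/2+o(1)}.$$

So Lemma 2.7 applies to $B'$ with $\epsilon:=w^{-1/(4c'q)}$. All but an $\epsilon J$ fraction of the queries make at least $J$ probes outside $B'$, and hence at most $j+1$ inside it. We conclude:

$$\text{all but a }w^{-\Omega(1)}\text{ fraction of queries lie in a labeled box and probe its label.} \tag{4}$$

Call a box *clean* if it is labeled, has the color of its label, and does not have the other color. By (3), (4) and the estimate for centers, a random box is unclean with probability at most $\theta:=w^{-\gamma}$, for some $\gamma=\gamma(q)\in(0,1/2]$.

*Boundaries:* Choose powers of two

$$R=\Theta(w^{\gamma/100}),\qquad C:=R^{32},\qquad k=\Theta(pR).$$

Split $[N]$ into $k$ blocks of $C$ segments each. A segment has length $\Theta(N/(pR^{33}))\ge d$, so it is a union of boxes. From each segment pick one box, its *sample*, uniformly and independently.

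Associate with each block its own $C$ samples and the first sample of the next block. Call the block *broken* unless these $C+1$ samples are all labeled, with one common label. The last block is broken by convention.

Fix the coloring and the samples. The red view knows which samples are red. In each block but the last, it names the first segment, if any, such that exactly one of that segment's sample and the next segment's sample is red. It can answer a query in that red sample. The blue view does the same with blue. By Lemmas 2.4 and 2.5, the expected number of hits is

$$O(kR^{-2}+p/\lg C+1)=O(p/\lg w).$$

Suppose the $C+1$ samples of a block are clean and their labels do not all have the same color. Then the red and blue patterns on the samples are complementary and non-constant, so the block is a hit. Labels that are not all equal receive both colors with probability at least $1/2$. Hence, for every block but the last,

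$$\Pr[\text{broken}]\le2\Pr[\text{hit}]+3\Pr[\text{one of its }C+1\text{ samples is unclean}].$$

Each sample is associated with at most two blocks, and $kC\theta=O(pR^{33}\theta)=o(p/\lg w)$. Therefore

$$\mathbb E[\text{number of broken blocks}]=O(p/\lg w). \tag{5}$$

*Publishing the labels:* Let $\mathcal L$ be the set of labels of unbroken blocks. Consecutive unbroken blocks share a sample, and so have the same label. Every maximal run of unbroken blocks is followed by a broken one. So (5) gives $\mathbb E|\mathcal L|=O(p/\lg w)$.

Let $I$ be a uniformly random box, and use it to replace the sample of its segment. The new samples have the same distribution as the old ones. By (5), the block containing $I$ is unbroken both before and after the replacement, except with probability $O(1/R)$. In that case $I$ has the same label as the unchanged samples of its block, so its label is in $\mathcal L$.

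By Markov's inequality we can fix the samples so that $\mathbb E|\mathcal L|=O(p/\lg w)$ and all but an $O(1/R)$ expected fraction of the boxes have a label in $\mathcal L$. Set $B_{j+1}:=B\cup\mathcal L$. Labels lie outside $B$, and $p/\lg w=O(b_{j+1})$. Thus $(\star_j)$ and (4) give $(\star_{j+1})$.

*Conclusion:* Let $Z$ describe $B_q$. Since $b_q=\alpha n/w$, Lemma 2.4 gives $H(Z)=O(\alpha n)$. By $(\star_q)$, all but a $w^{-\Omega(1)}$ fraction of the queries can be answered from $Z$ alone. The bit $x_i$ is determined by $\mathrm{Sum}(i-1)$ and $\mathrm{Sum}(i)$, so

$$N=H(x_1,\dots,x_N)\le O(\alpha n)+2w^{-\Omega(1)}N.$$

This is false for small enough $\alpha$. ∎

# 3 Lemmas

We prove the lemmas in the order in which they were stated.

*Proof of Lemma 2.4 (Views).* Encode each cell of $B$ by a continuation bit, $w-1$ address bits and its contents, and finish with a stop bit. This prefix-free code gives the bound on $H(Z)$. The two views together determine $X$, so

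$$I(V;V')=H(V)+H(V')-H(X)\le uw+2H(T)+2H(Z)-H(X)\le p(B).\qquad\square$$

For Lemma 2.5, and again in §5, we need to know that two short lists with many unpredictable items in common must share information.

**Lemma 3.1** (Shared items). *Let $S=S(V)$ and $S'=S'(V')$ be finite sets of expected size at most $\lambda$. Let $W\subseteq S\cap S'$ be a random set with $\Pr[W=W_0]\le\delta^{|W_0|}$ for every $W_0$, where $0<\delta<1$. Then*

$$\mathbb E|W|\le3\delta^{1/4}\lambda+2I(V;V')/\lg(1/\delta).$$

*Proof.* Let $\mu:=\mathbb E|W|$. The hypothesis gives $H(W)\ge\mu\lg(1/\delta)$.

Given $V$, the set $W$ is described by one bit for each element of $S$. A bit with mean $\phi$ has entropy at most $\phi\lg(e/\phi)$. By subadditivity and concavity, $H(W\mid V)\le\mu\lg(e\lambda/\mu)$, and the same holds for $V'$. Also

$$I(W;V)\le I(V';V)+I(W;V\mid V')\le I(V;V')+H(W\mid V').$$

Since $H(W)=I(W;V)+H(W\mid V)$, we obtain

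$$\mu\lg(1/\delta)\le I(V;V')+2\mu\lg(e\lambda/\mu).$$

If $\mu\ge e\delta^{1/4}\lambda$, the last term is at most half the left side. The lemma follows. □

We use twice that a sum of $m$ uniform bits takes any given value with probability at most $m^{-1/2}$.

*Proof of Lemma 2.5 (Pointing).* We may assume that $C$ exceeds a large constant. Put $Y_i:=2\,\mathrm{Sum}(i)-i$ and $\Delta:=C^{1/4}\sqrt g$. Call a block *calm* if each of its segments $(a,a+g]$ satisfies $|Y_i-Y_a|\le\Delta$ for all $i\in(a,a+2g]\cap[N]$. By Hoeffding's maximal inequality, a block fails to be calm with probability at most $2Ce^{-\sqrt C/4}=O(C^{-1/16})$.

When a view names $(a,a+g]$ and $(i,\mathrm{Sum}(i))$, put into its list the three pairs

$$(a,\lfloor Y_i/\Delta\rfloor+z),\qquad z\in\{-1,0,1\}.$$

Each list has at most $3k$ items. For every calm hit, $(a,\lfloor Y_a/\Delta\rfloor)$ is in both lists. Let $W$ consist of these pairs for the second, fourth, sixth, … calm hit. The number of calm hits is at most $2|W|+1$.

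The positions $a$ occurring in $W$ are at distance at least $Cg$ from each other and from $0$. Given the walk up to one such position, a prescribed value of $\lfloor Y_a/\Delta\rfloor$ at the next has probability at most

$$(\Delta+1)/\sqrt{Cg}\le2C^{-1/4}=:\delta.$$

Thus $\Pr[W=W_0]\le\delta^{|W_0|}$, and Lemma 3.1 completes the proof. □

*Proof of Lemma 2.6 (Bicolored boxes).* Write $p:=p(B)$ and $k:=N/d$. We may assume that $k/p$ exceeds a large constant. Take a power of two $C=\Theta((k/p)^{16/17})$, and group the intervals into $k/C$ blocks.

Fix a coloring and an offset $o\in[C]$. Each view names the $o$-th interval of a block whenever it can answer a query there. The hits are exactly the bicolored intervals at offset $o$. Applying Lemma 2.5 and summing over $o$, the expected number of bicolored intervals is

$$O(kC^{-1/16}+Cp)=O\big(k(p/k)^{1/17}\big).$$

For Definition 2.3, choose $d$ so that $N/d$ is within a factor two of the prescribed $k$. □

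The next fact is the theorem of Park and Pham [PP24, Theorem 1.1], applied to the upward closure of $\mathcal F$.

**Fact 3.2.** *There is an absolute constant $c_0\ge1$ as follows. Let $\mathcal F$ be a nonempty family of subsets of $[u]$, each of size at most $q$, and put $\kappa:=c_0\lg(2q)$. At least one of the following holds.*

*(a) A random set containing each element independently with probability $1/4$ contains a member of $\mathcal F$ with probability at least $1/2$.*

*(b) There is a family $\mathcal G$ with $\sum_{G\in\mathcal G}\kappa^{-|G|}\le1/2$ such that every member of $\mathcal F$ contains a member of $\mathcal G$.*

In case (b) we call the members of $\mathcal G$ *kernels*. They are nonempty, and at most $\kappa^h$ of them have size $h$.

*Proof of Lemma 2.7 (Many probes).* Let $\eta:=(\epsilon/2c)^{20}$. Choose $c'$ large enough that $\epsilon^{c'}\le\eta$ and $\Lambda\ge17cw\kappa/\eta$. Put $k_j:=p(B)\Lambda^{j-1}/\eta$. For $1\le j\le J$ we have $p(\emptyset)\le k_j\le k^*$. We construct published sets $B=B_1\subseteq B_2\subseteq\cdots$.

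*Round $j\le J$:* Take the partition for $k_j$. For each input and each box $I$ meeting $F$, apply Fact 3.2 to the family $\{Q(i)\setminus B_j:i\in I\cap F\}$. Call $I$ *robust* if (a) holds. Otherwise fix its kernels. Let $D_{j,h}$ be the union, over all boxes, of the kernels of size $h$. These cells are published $h$ rounds later. That is, for every $j\ge1$ we set

$$B_{j+1}:=B_j\cup\bigcup_{l\le\min(j,J)}D_{l,\,j+1-l}.$$

*Cost:* We claim that $p(B_j)\le\eta k_j$ for $j\le J$. This holds for $j=1$. Since $\mathbb E|D_{l,h}|\le ck_lh\kappa^h\le ck_l(2\kappa)^h$ and $\Lambda\ge4\kappa$,

$$\mathbb E|B_{j+1}\setminus B_j|\le ck_j\sum_{h\ge1}(2\kappa)^h\Lambda^{1-h}\le4c\kappa k_j.$$

Hence $p(B_{j+1})\le\eta k_j+16cw\kappa k_j\le\eta k_{j+1}$.

*Robust boxes are rare:* The union of two independent random sets of density $1/4$ has density less than $1/2$. So a robust box is red with probability at least $3/4$, and likewise blue. It is therefore bicolored with probability at least $1/2$. By Definition 2.3, in each round the fraction of hard queries in robust boxes is at most $2c\eta^{1/20}=\epsilon$.

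*Counting probes:* Fix an input and a hard query $i$, and start at $j=1$. While $j\le J$, proceed as follows. If the box of $i$ in round $j$ is robust, move to $j+1$. Otherwise $Q(i)\setminus B_j$ contains a kernel, of some size $h\ge1$. Collect its cells and move to $j+h$.

That kernel lies in $B_{j+h}\setminus B_j$, so the collected kernels are disjoint from each other and from $B$. The index advances by at least $J$ in total. Thus $J-|Q(i)\setminus B|$ is at most the number of rounds in which the box of $i$ is robust. The average of this number is at most $\epsilon J$. □

*Proof of Lemma 2.8 (First probe).* Let $\nu_i(a)$ be the probability that the tree for query $i$ outputs $a$ on a uniformly random memory. Call $i$ *light* for $x$ if $\nu_i(\mathrm{Sum}(i))\le n^{-1/4}$. At most $n^{1/4}$ values $a$ have $\nu_i(a)>n^{-1/4}$. So $i$ fails to be light with probability at most $n^{1/4}/\sqrt i$, which averages to $O(n^{-1/4})$ over $i\in[N]$. A light query makes at least one probe.

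Fix queries $i_1<\dots<i_s$ and values $a_1,\dots,a_s$. On a uniform memory, the probability that the trees output these values while probing pairwise disjoint sets is at most $\prod_l\nu_{i_l}(a_l)$. To see this, sum over tuples of root-to-leaf paths that read disjoint cells. The paths in each such tuple are followed independently.

Take a union bound over all choices with $0\le a_1\le\dots\le a_s\le n$ and all $\nu_{i_l}(a_l)\le n^{-1/4}$. The total probability is at most

$$\binom ns\binom{n+s}{s}n^{-s/4}\le\big(2e^2(n/s)^2n^{-1/4}\big)^s\le n^{-s/5}.$$

The map $Enc$ is injective, so any event is at most $2^r$ times as likely for $Enc(x)$ as for a uniform memory. Hence, except with probability $2^rn^{-s/5}\le n^{-s/10}$, there are no $s$ light queries with pairwise disjoint probe sets.

On the exceptional inputs publish nothing. On the others, publish the union of a maximal pairwise disjoint family of probe sets of light queries. Every light query meets this union. □

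# 4 Upper bound for prefix sums

We prove Theorem 1.3. As in [Păt08], each node of a tree passes a small *spill* to its parent, and the spill determines the sum of the node's bits (see also the exposition in [Yu19]). We choose the parameters so that each node fills exactly one cell.

Let $K:=\lceil3q\lg w\rceil$ and $K_0=n_0=1$, and define

$$a_j:=\lceil(w+K)/K_j\rceil,\qquad K_{j+1}:=a_jK_j-w,\qquad n_{j+1}:=a_jn_j.$$

Then $K\le K_{j+1}<K+K_j$. So $K_j\le qK\le\rho$ for $j\le q$, and $w/K_j\le a_j\le2w$.

*Levels:* For $0\le j<q$ we construct a representation of $n_j$ bits by $(n_j-K_j)/w$ cells and a spill, with three properties:

- The spill has $\sigma_j\le2^{K_j}e^{\epsilon_j}$ possible values, where $\epsilon_j:=2jn_j2^{-K}$.
- The spill determines the sum of the $n_j$ bits.
- Given the spill, each prefix sum can be computed with $j$ non-adaptive probes.

At level $0$ the spill is the bit itself. For level $j+1$, take $a_j$ structures of level $j$. Classify the $\sigma_j^{a_j}$ tuples of their spills by total sum. Cut each class into pieces of size $2^w$, with at most one smaller piece per class. The new spill names the piece, and one new cell holds the index of the tuple within the piece.

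The number of cells is $a_j(n_j-K_j)/w+1=(n_{j+1}-K_{j+1})/w$, and

$$\sigma_{j+1}\le\sigma_j^{a_j}2^{-w}+n_{j+1}+1\le2^{K_{j+1}}\big(e^{a_j\epsilon_j}+2n_{j+1}2^{-K}\big)\le2^{K_{j+1}}e^{\epsilon_{j+1}}.$$

One probe recovers the spills, and hence the sums, of all the children. The query then continues in a child that depends only on its position.

*The top cell:* Suppose $w\ge2\lg n$. Let $a:=\lfloor(w-\lceil\lg n\rceil-1)/K_{q-1}\rfloor$, so that $w/(4K_{q-1})\le a\le w$. Split the input into groups of $m:=an_{q-1}$ bits, padding the last one. Store each group as $a$ structures of level $q-1$.

Since $a\epsilon_{q-1}\le q(2w)^qw^{-3q}\le1/2$, the $a$ spills can be encoded jointly in $aK_{q-1}+1$ bits. So a single additional cell holds these spills and the sum of all bits before the group. Each query makes $q$ probes.

A group wastes $w-aK_{q-1}=O(\lg n+\rho)$ bits, and

$$w^q/(4\rho^{q-1})\le m\le(2w)^q.$$

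There are at most $n/m+1$ groups, which gives the stated redundancy.

If $w<2\lg n$, put the sum before the group in a cell of its own and take $a:=\lfloor(w-1)/K_{q-1}\rfloor$. This adds one probe, and a group still wastes $O(\lg n+\rho)$ bits. ∎

# 5 Balanced brackets and range minima

Data structures for Match and RMQ are defined as in Definition 2.1. Redundancy is measured from the logarithm of the number of possible tables of answers. That number is the Catalan number $\mathrm{Cat}_{n/2}\le2^n$ for brackets ($n$ even), and $\mathrm{Cat}_n\le4^n$ for range minima.

**Overview of the proof:** Both data structures can tell whether a given time is a record of a random walk. We take the records to be the hard queries. They are sparse at every scale, so the mere presence of a record in a box is unpredictable. This takes the place of the unpredictability of prefix sums, and (2) then applies unchanged.

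Let $Y_j=\xi_1+\dots+\xi_j$ be a walk with independent steps of one of two kinds: uniform in $\{-1,1\}$, or $1-g$ where $\Pr[g=l]=2^{-l-1}$ for $l\ge0$. Time $j$ is a *record* if $Y_j>Y_l$ for all $0\le l<j$. The records form a renewal process: after a record, the later records are those of the shifted walk.

Let $\pi_j$ be the probability that $j$ is a record, with $\pi_0=1$. Reversing the steps gives $\pi_j=\Pr[Y_1,\dots,Y_j>0]$. For i.i.d. integer steps that are at most $1$, the ballot theorem [Tak67] says that this probability equals $\mathbb E[\max(Y_j,0)]/j$. Our steps have mean zero and finite variance, so by the central limit theorem $\pi_j=\Theta(j^{-1/2})$.

Given that $(v,v+d]$ contains a record, the expected number of records in $(v,v+2d]$ is at least $\sum_{j=0}^d\pi_j=\Omega(\sqrt d)$. Unconditionally it is $O(d/\sqrt v)$. Hence, for $v\ge1$,

$$\Pr[(v,v+d]\text{ contains a record}]=O(\sqrt{d/v}). \tag{6}$$

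**Lemma 5.1** (Records). *Let $L$ be a power of two. Suppose the input of a scheme determines $N/L$ independent walks of length $L$, where $p(\emptyset)\le N/L\le2p(\emptyset)$. Suppose query $(\beta,j)$ reports whether $j$ is a record of walk $\beta$, and is hard exactly when it is one. Then the scheme is correlated up to $N/\sqrt L$.*

*Proof.* Given $k$, choose a power of two $d\in[1,L]$ with $N/\sqrt{dL}=\Theta(k)$. The boxes are the intervals $(ad,(a+1)d]$ in each walk. Call a box *occupied* if it contains a record. By (6), the expected number of occupied boxes is $O((N/L)\sqrt{L/d})=O(k)$. This is the first condition of Definition 2.3.

For the second, let $p:=p(B)$. We may assume that $k/p$ exceeds a large constant. Put $C:=\lceil(k/p)^{8/9}\rceil$ and fix a coloring. By (6), the expected number of occupied boxes with $a<C$ is $O(\sqrt C\,N/L)=O(Cp)$.

Divide the boxes with $a\ge C$ into $C$ classes according to $a\bmod C$. In one class, let $S$ be the set of red boxes, $S'$ the set of blue boxes, and $W:=S\cap S'$. The views determine $S$ and $S'$ respectively, and both sets consist of occupied boxes.

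Boxes of one class in the same walk are at distance at least $(C-1)d$ from each other and from time $0$. Apply (6) repeatedly, restarting the walk at the first record of the previous box. It follows that any fixed set $W_0$ of boxes in the class is entirely occupied with probability at most $\delta^{|W_0|}$, where $\delta=O(C^{-1/2})$.

Apply Lemma 3.1 with $\lambda$ equal to the expected number of occupied boxes in the class, and sum over the classes. The expected number of bicolored boxes is

$$O(kC^{-1/8}+Cp)=O\big(k(p/k)^{1/9}\big).$$

It remains to weight each box $I$ by its number $m_I$ of records. By the renewal property,

$$\mathbb E[m_I^2\mid m_I>0]\le2\Big(\sum_{j=0}^d\pi_j\Big)^2=O(d),$$

so $\mathbb E\sum_Im_I^2=O(kd)$. By Cauchy–Schwarz, the expected number of records in bicolored boxes is $O(k\sqrt d\,(p/k)^{1/18})$. Finally, $\mathbb E|F|=\Theta((N/L)\sqrt L)=\Theta(k\sqrt d)$. □

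## 5.1 Proof of Theorem 1.4

We may assume $q\le w$. For each problem we build a scheme with

$$p(\emptyset)\le r+O(\sqrt n\lg n).$$

The input will be a sequence of independent steps $\zeta_1,\dots,\zeta_n$, with partial sums $h_0=0,h_1,\dots,h_n$. For any $1\le i<t\le n$, the scheme will decide with $q$ probes whether

$$h_l>h_i\quad\text{for all }l\in(i,t]. \tag{7}$$

*Brackets:* Let $X$ be a uniform string of $n$ brackets, with $\zeta_l=1$ for an opening bracket and $\zeta_l=-1$ for a closing one. Let $T$ list the positions and types of the unmatched brackets. Their number is $h_n-2\min_lh_l$, which is even and has expectation $O(\sqrt n)$. So $H(T)=O(\sqrt n\lg n)$.

Rewrite the first half of the unmatched brackets as opening and the second half as closing. The result is balanced and preserves all matched pairs of $X$. Let $M$ be its encoding. Then $(M,T)$ determines $X$, and $uw-H(X)\le r$.

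Condition (7) says that bracket $i+1$ of $X$ is opening and is not matched by position $t$. If this bracket is listed in $T$, the advice gives the answer. Otherwise we test whether $\mathrm{Match}(i+1)>t$.

*Range minima:* Let $X=(g_1,\dots,g_n)$ consist of independent geometric variables as above, and put $\zeta_l:=1-g_l$. Then $H(X)=2n$, so $uw-H(X)\le r$.

Run a stack as follows. At time $l$, attempt $g_l$ pops and then push $l$. Let $T$ list, with multiplicity, the times of the pops that fail because the stack is empty. Their number is $\max(0,\max_{l\ge1}(1-h_l))$, which has expectation $O(\sqrt n)$. So again $H(T)=O(\sqrt n\lg n)$.

Give entry $l$ of the array a new real value, larger than the values remaining on the stack and smaller than those just popped. This is possible because values increase along the stack. Let $M$ encode this array.

The stack after time $t$ consists of those $i$ with $\mathrm{RMQ}(i,t)=i$. Hence $M$ determines the successful pops, and $(M,T)$ determines $X$. While $i$ remains on the stack, the number of entries above it after time $l$ is $h_l-h_i$. So $i$ survives through time $t$ exactly when (7) holds, and one RMQ query decides this.

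*Applying the lemma:* If $p(\emptyset)>N$, the first bound of the theorem is immediate. Otherwise let $L$ be the largest power of two with $L\le N/p(\emptyset)$. For $1\le\beta\le N/L$, put $t_\beta:=\beta L+1$ and consider the walk

$$Y^\beta_j:=h_{t_\beta}-h_{t_\beta-j},\qquad 0\le j\le L.$$

These walks are independent. Time $j$ is a record of walk $\beta$ exactly when (7) holds for $t=t_\beta$ and $i=t_\beta-j$. By Lemma 5.1 and (2),

$$p(\emptyset)\ge\frac{N/\sqrt L}{(w\lg^{O(1)}w)^q}\ge\frac{\sqrt{N\,p(\emptyset)}}{(w\lg^{O(1)}w)^q}.$$

So $p(\emptyset)\ge N/(w\lg^{O(1)}w)^{2q}$, which gives the first bound.

For the second, note that $(w\lg^Aw)^2\le w^3$ for large $n$. If $w^{12q}\le n$, then $n/w^{3q}\ge n^{3/4}$, and the first bound gives $r\ge n/(2w^{3q})\ge n/w^{12q}$. If $w^{12q}>n$, there is nothing to prove. ∎

# 6 Open problems

For cells of exactly $\lg n$ bits, Theorems 1.1 and 1.3 differ by one probe, which our data structure spends on the sum preceding a group. We do not know whether that probe is necessary. We also do not know whether Theorem 1.2 is tight for $w=\Theta(\lg n)$ and $q$ close to $\lg n/\lg\lg n$. A positive answer would follow from a version of [Yu19] with $1+o(1)$ probes per level and branching $w^{1-o(1)}$. For brackets and range minima, the best constant in the exponent remains open.

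# References

[ALWZ21] R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. *Annals of Mathematics*, 194(3), 2021.

[GM07] A. Gál and P. B. Miltersen. The cell probe complexity of succinct data structures. *Theoretical Computer Science*, 379(3), 2007.

[Liu21] M. Liu. Nearly tight lower bound for range minimum query via probe-by-probe information accounting. arXiv:2111.02318.

[LY20] M. Liu and H. Yu. Lower bound for succinct range minimum query. STOC 2020.

[NR18] S. Natarajan Ramamoorthy and A. Rao. Lower bounds on non-adaptive data structures maintaining sets of numbers, from sunflowers. CCC 2018.

[NS14] G. Navarro and K. Sadakane. Fully functional static and dynamic succinct trees. *ACM Transactions on Algorithms*, 10(3), 2014.

[Păt08] M. Pătraşcu. Succincter. FOCS 2008.

[PP24] J. Park and H. T. Pham. A proof of the Kahn–Kalai conjecture. *Journal of the American Mathematical Society*, 37(1), 2024.

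[PV10] M. Pătraşcu and E. Viola. Cell-probe lower bounds for succinct partial sums. SODA 2010.

[Ros14] B. Rossman. The monotone complexity of $k$-clique on random graphs. *SIAM Journal on Computing*, 43(1), 2014.

[Tak67] L. Takács. *Combinatorial Methods in the Theory of Stochastic Processes*. Wiley, 1967.

[Vio09] E. Viola. Cell-probe lower bounds for prefix sums. arXiv:0906.1370, 2009.

[Vio23] E. Viola. New sampling lower bounds via the separator. CCC 2023.

[Yu19] H. Yu. Optimal succinct rank data structure via approximate nonnegative tensor decomposition. STOC 2019.
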